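# Nonintersecting Brownian paths near a tacnode: classification and universality

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider infinitely many nonintersecting Brownian paths forming two groups, whose inner boundaries are asymptotic to opposite parabolas. We determine all Gibbs measures of this shape. The extremal ones are indexed by the two parabolas and by an integer $k$, the number of paths that change groups. For $k=0$ we obtain two independent Airy line ensembles conditioned not to meet, and we show that this is the tacnode process of Adler, Ferrari and van Moerbeke. It follows that nonintersecting Brownian bridges with *arbitrary* boundary data are tight, and have only mixtures of these measures as limits, as soon as the curves bordering the gap are approximately parabolic.

## 1. Introduction

At a regular edge of a large family of nonintersecting paths one sees the Airy line ensemble [PS]. Corwin and Hammond [CH] showed that it is invariant under resampling by nonintersecting Brownian bridges. Aggarwal and Huang [AH] proved a converse: an ensemble with this Gibbs property and an approximately parabolic top curve is an affine shift of the Airy line ensemble. Their theorem identifies edge limits in models for which no formula is available.

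When two edges touch, one has a *tacnode*. Adler, Ferrari and van Moerbeke [AFvM] computed the limiting kernel for two packed groups of continuous-time random walks. Brownian bridges with two starting and two ending points were treated by Delvaux, Kuijlaars and Zhang [DKZ], Johansson [J13], and Ferrari and Vető [FV]; the formulas were compared in [AJvM, De]. The same process occurs in the double Aztec diamond [AJvM] and for bridges on a circle [LW]. On the circle, Buckingham and Liechty [BuL] also found a $k$-tacnode kernel, for which $k$ particles change sides. Recent work concerns the asymptotics of the limit process [YZ, Xu]. In each of these models the limit is obtained from an exact formula for the correlation functions. To our knowledge, neither a characterization of the process nor a result for general boundary data was available.

This paper provides both, for every ratio of the two curvatures and every number $k$ of crossing paths. The limit found in [AFvM] is thereby shown to be forced by the Gibbs property and the shape of the gap. We also obtain convergence of the paths themselves, and make exact the picture of two touching Airy processes suggested in [AFvM].

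The theorem of [AH] is used as a black box. It does not apply to either half of a tacnode, because each half is compressed by the other. The main point is to undo this compression, although it is transmitted to infinitely many curves. Proposition 4.1 reduces that problem to an estimate for a single curve. Its proof reverses double-dimer loops [Ke], in the spirit of Sheffield's cluster swapping [Sh]. The resampling arguments follow the method of [CH], and log-concavity was used for line ensembles by Wu [Wu]. Baik and Liu [BaL] related the width of nonintersecting paths to two independent Airy processes, and their identity enters Section 8.

### Outline

Section 2 states the results. Section 3 contains two resampling lemmas and Section 4 the crossing inequality. The case $k=0$ is settled in Section 5. Section 6 proves tightness, and Section 7 treats general $k$. In Section 8 we return to finite systems. The known results that we use are stated in the Appendix as (A1)–(A5).

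## 2. Model and results

Brownian bridges have variance $2$ per unit time. A *line ensemble* is a random family $X=(X_i)$ of continuous curves with $X_i<X_{i+1}$, indexed by an interval of $\mathbb Z$ and defined on an interval of time. Convergence in law refers to uniform convergence on compact sets of indices and times.

For a box $\Lambda=\{i,\dots,j\}\times(u,v)$, let $\gamma_\Lambda(\cdot\,|X)$ be the law obtained as follows. Replace $X_i,\dots,X_j$ on $(u,v)$ by independent Brownian bridges with the same endpoints, conditioned to avoid each other, the *floor* $X_{i-1}$ and the *ceiling* $X_{j+1}$. We call $X$ *Gibbs* if $\gamma_\Lambda(\cdot\,|X)$ is its conditional law given the outside of $\Lambda$, for every box having a floor and a ceiling. Extreme curves may be identically $\pm\infty$. Thus any finite family of nonintersecting bridges is Gibbs.

Fix $a,b>0$. An ensemble on $\mathbb Z\times\mathbb R$ has *flux* $k\in\mathbb Z$ if, almost surely,
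$$
\lim_{t\to\infty}t^{-2}\bigl(X_0(-t),\,X_1(-t),\,X_k(t),\,X_{k+1}(t)\bigr)=(-a,b,-a,b). \tag{2.1}
$$
For $k>0$, the curves $X_1,\dots,X_k$ arrive with the upper group and leave with the lower one.

Let $p,q$ be quadratic polynomials with leading coefficients $-a$ and $b$, and put $\zeta_j=(3\pi j/2)^{2/3}$. We say that $X$ has *profile* $(p,q)$ if, locally uniformly in $t$,
$$
X_{-j}(t)+a^{-1/3}\zeta_j\to p(t),\qquad X_j(t)-b^{-1/3}\zeta_j\to q(t)\qquad (j\to\infty). \tag{2.2}
$$
Since $\zeta_{j+1}-\zeta_j\to0$, a shift of the labels does not change the profile.

Finally, take independent stationary Airy line ensembles $\mathcal A=(\mathcal A_1>\mathcal A_2>\cdots)$ and $\mathcal A'$, and set
$$
L_j(t)=p(t)+a^{-1/3}\mathcal A_j(a^{2/3}t),\qquad U_j(t)=q(t)-b^{-1/3}\mathcal A'_j(b^{2/3}t). \tag{2.3}
$$

**Theorem 2.1.** *Let $k\in\mathbb Z$.*

(a) *For every $(p,q)$ there is exactly one law $\mathcal T_k(p,q)$ of a Gibbs ensemble with flux $k$ and profile $(p,q)$.*

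(b) *Every Gibbs ensemble with flux $k$ almost surely has a profile $(p,q)$, possibly random. Its conditional law given the profile is $\mathcal T_k(p,q)$.*

(c) *The event $E=\{L_1<U_1\text{ on }\mathbb R\}$ has positive probability, and $\mathcal T_0(p,q)$ is the law of $X_{1-j}=L_j$, $X_j=U_j$, $j\ge1$, conditioned on $E$.*

Up to translations, shears and Brownian scaling, three parameters remain: the flux, the ratio $b/a$, and the separation $\min(q-p)$.

**Theorem 2.2.** *Let $X^n$ be Gibbs ensembles whose index and time intervals exhaust $\mathbb Z$ and $\mathbb R$. Put*
$$
e_n(t)=|X^n_0(-t)+at^2|+|X^n_1(-t)-bt^2|+|X^n_k(t)+at^2|+|X^n_{k+1}(t)-bt^2|.
$$
*Suppose that for each $\varepsilon>0$ there is $K$ such that, for every $R$,*
$$
\liminf_{n\to\infty}\mathbb P\bigl(e_n(t)\le\varepsilon t^2+K\text{ for all }t\in[0,R]\bigr)\ge1-\varepsilon. \tag{2.4}
$$
*Then $(X^n)$ is tight, and every limit point is a mixture of the laws $\mathcal T_k(p,q)$.*

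Nothing is assumed about the boundary data or the other curves. Condition (2.4) is also necessary for convergence to such a mixture. It does not see the lower-order coefficients of $p$ and $q$, so mixtures cannot be excluded. The next result determines these coefficients.

Let $L^n$ and $U^n$ be independent finite families of nonintersecting bridges on $[u_n,v_n]$, where $u_n\to-\infty$ and $v_n\to\infty$. Their endpoints are arbitrary, except that those of $L^n$ lie below those of $U^n$. List all starting points $x_i$ and ending points $y_i$ increasingly, with $i\le0$ for $L^n$ and $i\ge1$ for $U^n$. For $k\ge0$, let $X^{n,k}$ be the family of nonintersecting bridges from $x_i$ to $y_{i-k}$. Its $k$ lowest curves, for which $y_{i-k}$ is undefined, end at any points below all the $y_i$.

**Theorem 2.3.** *If $L^n$ and $U^n$ converge in law to the ensembles $L$ and $U$ of (2.3), then $X^{n,k}$ converges in law to $\mathcal T_k(p,q)$.*

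Coinciding endpoints are covered by approximation and a diagonal argument. In particular, by the edge limit in [CH], the bridges of [J13, FV] converge as paths. The process of [FV] with parameters $\lambda,\sigma$ is $\mathcal T_0\bigl(-t^2-\sigma,\sqrt\lambda\,(t^2+\sigma)\bigr)$. If $k$ of their bridges are sent from the upper starting point to the lower ending point, $\mathcal T_0$ is replaced by $\mathcal T_k$.

The model of [AFvM] consists of nonintersecting continuous-time simple random walks on the time interval $[-t,t]$, starting and ending at the sites of $\mathbb Z\setminus\{-m,\dots,m\}$. Label them increasingly, the walk from $-m-1$ having label $0$.

**Theorem 2.4.** *Let $m=\lfloor2t+\sigma t^{1/3}\rfloor$, and rescale space by $t^{1/3}$ and time by $t^{2/3}$. As $t\to\infty$, the labelled walks converge in finite-dimensional distributions to $\mathcal T_0(-s^2-\sigma,\,s^2+\sigma)$. Hence the positions of the curves of this ensemble form the tacnode process of [AFvM, Theorem 2.2].*

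Two points are left open. Our shape hypothesis is uniform in time, whereas [AH] needs only a one-point hypothesis. Also, we expect that the $k$-tacnode kernel of [BuL] describes $\mathcal T_k$ for $a=b$, but we do not prove this.

We shall use two symmetries: the reflection $X_i(t)\mapsto-X_{1-i}(t)$, which exchanges $a$ and $b$, and the time reversal $X_i(t)\mapsto X_{i+k}(-t)$. Both turn flux $k$ into flux $-k$.

## 3. Shifts and barriers

A *bump* of height $D\in\mathbb R$ on $[t-r,t+r]$ is the continuous function that equals $D$ at $t$, is linear on both halves of the interval, and vanishes elsewhere. Write $\Delta_i=X_i(t-r)+X_i(t+r)-2X_i(t)$.

**Lemma 3.1.** *Let $X$ be Gibbs, and let $\Phi$ add this bump to the curves in a finite index set $I$. If $A$ is a set of ordered configurations such that $\Phi(A)$ also consists of ordered configurations, then*
$$
\mathbb P\bigl(X\in\Phi(A)\bigr)=\mathbb E\Bigl[\mathbf 1_A(X)\exp\sum_{i\in I}\frac{D(\Delta_i-D)}{2r}\Bigr].
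$$
*For several bumps with disjoint supports, the exponents add.*

*Proof.* Condition on the outside of a box containing the shift, and apply the Cameron–Martin formula to the free bridges. The indicator of nonintersection equals one on both $A$ and $\Phi(A)$. ∎

**Lemma 3.2.** *Let $V(t)=l(t)-\beta|t-t_0|$, with $l$ affine and $\beta>0$. Let $B_1<\dots<B_m$ be nonintersecting bridges on $[u,v]$, with a floor $f\le V$ and any ceiling. Suppose that $B_m\le V$ at $u$ and $v$. Then, for $K\ge0$,*
$$
\mathbb P\bigl(B_m(t)>l(t)+K-2^{-m}\beta|t-t_0|\text{ for some }t\bigr)\le Ce^{-cK},
$$
*where $c,C>0$ depend only on $m$ and $\beta$.*

*Proof.* We may take $l=0$ and $t_0=0$. First let $m=1$. Let $W(0)$ have density proportional to $x^2e^{-\beta x}$ on $(0,\infty)$. From $W(0)$, run independent three-dimensional Bessel processes of variance $2$ in both time directions.

Given $W(u)$ and $W(v)$, the process $W$ is a positive Brownian bridge, weighted by $e^{-\beta W(0)}$ if $u<0<v$. By the Cameron–Martin formula, $V+W$ is then a Brownian bridge conditioned to stay above $V$. It dominates $B_1$ by monotonicity (A1). Moreover,
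$$
\mathbb P\bigl(W(t)>K+\beta|t|/2\text{ for some }t\bigr)\le Ce^{-cK},
$$
because on each half-line $W$ is bounded by $W(0)$ plus the norm of a three-dimensional Brownian motion.

For general $m$, apply this bound to $B_1,B_2,\dots$ in turn, each conditionally on the other curves. At each step use $K/m$ in place of $K$, and halve $\beta$. ∎

## 4. A crossing inequality

**Proposition 4.1.** *Let $B_1>\dots>B_m$, $m\ge2$, be nonintersecting bridges on $[u,v]$, with a continuous floor and no ceiling. Let $h$ be continuous, with $h>B_1$ at $u$ and $v$. Put $F_j=\mathbb P(B_j<h\text{ on }[u,v])$. If $F_1>0$, then*
$$
F_1\ge\exp(-F_2/F_1). \tag{4.1}
$$

The bound involves neither $m$ nor the length of the interval, and $F_1/F_2$ is a conditional probability concerning one curve only.

*Proof.* **Step 1:** *A discrete inequality.* Choose uniformly $m$ nonintersecting paths with steps $\pm1$, given endpoints and a given floor. Call *faces* the lattice points of the parity that the paths do not visit. Let $H(x)$ be the number of paths above the face $x$. For a set $\mathcal D$ of faces, put $N(H)=\max_{\mathcal D}H$ and $\rho_r=\mathbb P(N=r)$. We claim that
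$$
(r+1)\rho_0\rho_{r+1}\le\rho_1\rho_r,\qquad r\ge1. \tag{4.2}
$$

Splitting each vertex into an edge identifies the configurations with the dimer covers of a piece of the honeycomb lattice, and $H$ with their height function. The superposition of two covers consists of doubled edges and disjoint simple loops. The pairs $(H,H')$ with a given superposition correspond bijectively to the choices of a sign $\epsilon_\lambda=\pm1$ for each loop $\lambda$. The sum $H+H'$ does not depend on the signs, and
$$
H-H'=\sum_\lambda\epsilon_\lambda\mathbf 1_{\text{interior of }\lambda}.
$$

Fix a superposition, and let $\mathcal L$ be the set of its loops that enclose a face of $\mathcal D$. Consider a pair with $N(H)=0$ and $N(H')=r+1$. Changing a sign from $+1$ to $-1$ lowers $H$ by one inside the loop. Since heights are nonnegative, all signs on $\mathcal L$ must be $-1$. Thus the pair is determined by its signs off $\mathcal L$, and for $x\in\mathcal D$ the number of loops around $x$ is $H'(x)$.

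For $1\le j\le r+1$, change the signs of those loops of $\mathcal L$ that are enclosed by exactly $j-1$ other loops. On $\mathcal D$, this replaces $(0,H')$ by
$$
\bigl(\mathbf 1_{\{H'\ge j\}},\ H'-\mathbf 1_{\{H'\ge j\}}\bigr),
$$
whose two maxima are $1$ and $r$. Different $j$, or different original pairs, give different new pairs. Summing over superpositions proves (4.2).

**Step 2:** *Summation and limit.* If $\rho_0>0$, then (4.2) gives $\rho_r\le\rho_0(\rho_1/\rho_0)^r/r!$. Hence $1\le\rho_0\exp(\rho_1/\rho_0)$.

Now approximate the bridges by random walk bridges, and let $\mathcal D$ be the set of faces above $h$. A Brownian bridge almost surely does not touch a continuous curve without crossing it (A1). Therefore $\rho_0\to F_1$ and $\rho_0+\rho_1\to F_2$, which gives (4.1). ∎

## 5. Flux zero: removing the interaction

In (2.3), $\sup L_1$ is an affine image of a GOE Tracy–Widom variable, by stationarity and (A2). The same holds for $\inf U_1$. Hence $\mathbb P(E)\ge\mathbb P(L_1<0<U_1)>0$.

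Define $\mathcal T_0(p,q)$ as in Theorem 2.1(c). It is Gibbs by construction, and by (A2) it has flux $0$ and profile $(p,q)$.

**Proposition 5.1.** *Every Gibbs ensemble with flux $0$ is a mixture of the laws $\mathcal T_0(p,q)$.*

*Proof.* By (A5) we may assume that its law $\mu$ is tail trivial. In this proof write $L_j=X_{1-j}$ and $U_j=X_j$. We regard $\mu$ as a measure on the space of pairs of ordered half-ensembles $(L,U)$, carried by
$$
\Omega=\{L_1<U_1\text{ on }\mathbb R\}.
$$

Let $\Lambda_n=\{1-n,\dots,n\}\times(-n,n)$ and $\gamma_n=\gamma_{\Lambda_n}$. Let $\pi_n$ be the kernel that resamples the two halves in $\Lambda_n$ independently, ignoring the constraint between $L_1$ and $U_1$. Put $Z_n=\pi_n(\Omega)$. This is a function of the outside of $\Lambda_n$, it is positive on $\Omega$, and there
$$
\gamma_n=\pi_n(\,\cdot\cap\Omega)/Z_n.
$$

**Step 1:** *A separating function.* Almost surely there are rational $s,M>0$ and a compactly supported piecewise linear $g$ with rational vertices such that, on all of $\mathbb R$,
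$$
L_1<h:=\min(g-s,\,M-|t|),\qquad U_1>h':=\max(g+s,\,|t|-M).
$$
There are countably many choices. Fix one for which this event $G$ has probability $2\theta>0$. By (A5), almost surely $\gamma_n(G)\ge\theta$ for all large $n$. For such $n$, the configuration outside $\Lambda_n$ satisfies the constraints defining $G$.

Write $\alpha(f)=\pi_n(L_1<f)$ and $\alpha'(f)=\pi_n(U_1>f)$, the inequalities being imposed on $[-n,n]$. Then
$$
\alpha(h)\alpha'(h')=\gamma_n(G)Z_n\ge\theta Z_n\ge\theta\,\alpha(g)\alpha'(h').
$$
Consequently
$$
\alpha(h)\ge\theta\alpha(g). \tag{5.1}
$$

**Step 2:** *One curve.* We claim that there is $c_1>0$, depending only on $g,s,M$, such that for the large $n$ just considered,
$$
\pi_n(L_1<g\mid L_2<h)\ge c_1. \tag{5.2}
$$
Condition on the lower curves. By Lemma 3.2, for a suitable constant $K>0$ we have $L_1\le M+K-|t|/2$ on $[-n,n]$ with probability at least $1/2$. Choose $R$ with $y:=M+K-R/2<\inf g-1$. With probability at least $1/2$, then, $L_1\le y$ for $R\le|t|\le n$.

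Given such values, $L_1$ on $[-R,R]$ is dominated by a bridge with both endpoints at height $y$, conditioned to stay above $h$. Since $h<g$, this bridge stays below $g$ with a positive probability independent of $n$. This proves (5.2).

**Step 3:** *All curves.* By (5.2) and (5.1),
$$
\pi_n(L_2<h)\le\frac{\alpha(g)}{c_1}\le\frac{\alpha(h)}{\theta c_1}.
$$
Proposition 4.1 now gives $\alpha(h)\ge e^{-1/(\theta c_1)}$. The same argument applies to $\alpha'(h')$. Since $Z_n\ge\alpha(h)\alpha'(h')$, there is a constant $c>0$ with
$$
\liminf_nZ_n\ge c\qquad\mu\text{-almost surely}. \tag{5.3}
$$

**Step 4:** *The unconditioned measure.* Define
$$
\nu_n=\int\mu(dX)\,Z_n(X)^{-1}\pi_n(\cdot\,|X),\qquad\Omega_n=\{Z_n>0\}.
$$
Then $\nu_n$ is carried by $\Omega_n$, and its restriction to $\Omega$ is $\mu\gamma_n=\mu$. For $n\le m$ we have $\Omega_n\subset\Omega_m$ and $\nu_m\pi_n=\nu_m$. Thus, for $F\ge0$,
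$$
\nu_m(F\mathbf 1_{\Omega_n})=\nu_m(\mathbf 1_{\Omega_n}\pi_nF)=\nu_m(\mathbf 1_\Omega Z_n^{-1}\pi_nF)=\nu_n(F).
$$
So $\nu_n$ increases to a measure $\nu$, which is invariant under every $\pi_n$ and restricts to $\mu$ on $\Omega$.

This measure is finite. Indeed, for $m\ge n$,
$$
\gamma_m(1/Z_n)=\pi_m(\Omega_n)/Z_m\le1/Z_m.
$$
Truncate $1/Z_n$, let $m\to\infty$, and use (A5) and (5.3). We obtain $\nu_n(1)=\mu(1/Z_n)\le1/c$.

**Step 5:** *Identification.* For a tail event $B$ we have $\nu_n(B)=\mu(\mathbf 1_B/Z_n)$. So $\nu$, once normalized, is tail trivial and satisfies (2.1) with $k=0$.

Under this law, $L$ is Gibbs with no ceiling, conditionally on $U$. By (A3), its conditional law is that of the first ensemble in (2.3), with a possibly random $p$ independent of $\mathcal A$. By (A2), $p$ is determined by the curves of large index. It is therefore a tail variable, hence constant.

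Thus $L$ is independent of $U$ and has the law (2.3). The same holds for $U$. Restricting to $\Omega$ gives $\mu=\mathcal T_0(p,q)$. ∎

## 6. Tightness

We first transfer lower bounds from one curve to the curves beneath it. The constant $C_0$ below comes from the watermelon bound (A4).

**Lemma 6.1.** *Let $X$ be Gibbs, let $i<\kappa$ and $m\ge\kappa-i+1$, and let $J$ be an interval of length at most $\ell$. For $x>0$ put $w=C_0\sqrt{m\ell}+x$. Each of the following events has probability at most $2e^{-x^2/\ell}$.*

(i) *With $\chi$ the affine function agreeing with $X_\kappa$ at the ends of $J$: $X_\kappa>\chi+w$ at the midpoint of $J$, and $X_i<\chi-w$ throughout $J$.*

(ii) *With $y\in\mathbb R$ and disjoint subintervals $J_-<J_+$ of $J$ given: $X_{\kappa+1}\ge y$ on $J$, the curve $X_i$ is at least $y$ somewhere in each of $J_\pm$, and $X_i<y-2w$ somewhere between $J_-$ and $J_+$.*

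*Proof.* For (i), resample $X_{i+1},\dots,X_\kappa$ on $J$. Remove the ceiling, raise the endpoints to $\chi$, and raise the floor to $\chi-w$.

For (ii), resample $X_i,\dots,X_\kappa$ between the first time in $J_-$ and the last time in $J_+$ at which $X_i\ge y$. Remove the floor, lower the endpoints to $y-w$, and lower the ceiling to $y$.

In both cases we compare with a watermelon conditioned on an event of probability at least $1-\eta$, where $\eta=e^{-x^2/\ell}$. By (A1) and (A4), the probability in question is at most $\min(1,\eta/(1-\eta))\le2\eta$. ∎

**Lemma 6.2.** *Let $X$ be Gibbs with flux $k$. Almost surely, as $t\to+\infty$, $X_i(t)/t^2$ tends to $-a$ for $i\le k$ and to $b$ for $i>k$. The same holds as $t\to-\infty$, with $0$ in place of $k$.*

*Proof.* By symmetry and ordering, it suffices to bound $X_i$ from below for $i<k$ and $t\to+\infty$. Fix a small $\delta>0$. For integers $T$, put
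$$
J_-=[(1-2\delta)T,(1-\delta)T],\qquad J_+=[(1+\delta)T,(1+2\delta)T].
$$
Use Lemma 6.1 with $\kappa=k$, $\ell=4\delta T$ and $x=T$. Then $w=O(T)$, and the probabilities are summable in $T$.

On each of $J_\pm$, the curve $X_k$ exceeds its chord at the midpoint by $(a\delta^2/4+o(1))T^2$. By (i) and the Borel–Cantelli lemma, for all large $T$ the curve $X_i$ exceeds $y=-a(1+3\delta)^2T^2$ somewhere in each of $J_\pm$. By (ii), eventually $X_i\ge y-2w$ between them. Let $\delta\to0$. ∎

**Proposition 6.3.** *Under the hypotheses of Theorem 2.2, $(X^n)$ is tight, and its limit points are Gibbs with flux $k$.*

*Proof.* We drop the superscript $n$. By time reversal, we may take $k\ge0$ in Steps 1 and 2. In those steps $N$ is an integer, $S=N^{1/3}$, and "with high probability" refers to the limit $n\to\infty$ followed by $N\to\infty$.

For any fixed $\delta>0$, condition (2.4) puts its four curves within $\delta S^2$ of their parabolas, with high probability, up to times of order $S$. In particular $X_{k+1}\ge-\delta S^2$ for both signs of time, since $X_{k+1}\ge X_1$.

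**Step 1:** *Lower bounds.* Apply Lemma 6.1(i) with
$$
i=-N,\quad\kappa=k,\quad m=2N,\quad J=[S,(1+\Gamma)S],\quad\ell=\Gamma S,\quad x=S^2.
$$
Here $w=(C_0\sqrt{2\Gamma}+1)S^2$, while $X_k$ exceeds its chord at the midpoint by at least $(a\Gamma^2/4-2\delta)S^2$. For a large constant $\Gamma$, it follows that with high probability $X_{-N}\ge-C'S^2$ somewhere in $J$. The same holds in $-J$, using $\kappa=0$.

Part (ii), with $\kappa=k$, then gives a constant $C>0$ such that, with high probability,
$$
X_{-N}\ge-CS^2\quad\text{on }[-S,S]. \tag{6.1}
$$

**Step 2:** *The curves do not accumulate.* Fix $R$ and put $i=k-N+1$. We show that with high probability $X_i<-1$ on $[-R,R]$. For $y\ge0$ and $u\in[0,1]$, let
$$
f_y(u)=-y(1-u)-Cu+2\sqrt{2u(1-u)}.
$$
Its maximum is positive for $y=0$ and negative for large $y$. So the maximum vanishes for some $y_0>0$, at a point $u_*\in(0,1)$. Taking $y$ slightly larger than $y_0$, we find $\delta>0$ with
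$$
\max f_y<-2\delta,\qquad f_y(u_*)>-au_*^2/2.
$$

Suppose that there is a first time $\tau\in[-R,R]$ with $X_i(\tau)\ge-1$. Resample the $N$ curves $X_i,\dots,X_k$ on $[\tau,S]$. By (6.1), outside an event of small probability they dominate a watermelon from $(\tau,-yS^2)$ to $(S,-CS^2)$, conditioned to stay below $-\delta S^2$.

By (A4), the top curve of this watermelon is uniformly $S^2(f_y(t/S)+o(1))$. The conditioning therefore has probability tending to one. With conditional probability tending to one we get $X_k(u_*S)\ge-au_*^2S^2/2$. By (2.4), this event has vanishing probability, which proves the claim.

Steps 1 and 2 also hold after reflection. Hence $\sup_{|t|\le R}|X^n_i(t)|$ is tight for all $i$ and $R$, and
$$
\lim_{j\to\infty}\liminf_{n\to\infty}\mathbb P\bigl(X^n_{-j}<-1\text{ and }X^n_j>1\text{ on }[-R,R]\bigr)=1. \tag{6.2}
$$

**Step 3:** *Gaps.* Fix $i$, $R$ and $\varepsilon$. Choose $j>|i|+1$ and $M$ so that, for large $n$, the following holds with probability at least $1-\varepsilon$: on $[-R-1,R+1]$ we have $X_{-j}<-1$ and $X_j>1$, and the curves between them have endpoints in $[-M,M]$. Condition on these two curves and these endpoints.

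Given the curves above $X_i$, the curves $X_{-j+1},\dots,X_i$ are dominated by bridges with floor $-1$, no ceiling, and fixed endpoints above $M$. They therefore stay below $-1/2$ on $[-R,R]$ with probability at least $c=c(j,M,R)>0$. Given these lower curves, the remaining ones likewise stay above $1/2$ with probability at least $c$.

Put $A_\delta=\{X_{i+1}-X_i>\delta\text{ on }[-R,R]\}$. We have shown that $A_1$ has conditional probability at least $c^2$, while $A_0$ has probability one. The conditional law is a Gaussian measure restricted to a convex set, so it is log-concave [Bo]. For $0<\delta<1$ we have $\delta A_1+(1-\delta)A_0\subset A_\delta$. Hence $A_\delta$ has conditional probability at least $c^{2\delta}$.

It follows that the reciprocal of $\min_{[-R,R]}(X^n_{i+1}-X^n_i)$ is tight.

**Step 4:** *Equicontinuity.* Apply Lemma 3.1 to the curve $X_i$, with $D=\pm r^{1/3}$. It gives
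$$
\mathbb P\bigl(|\Delta_i|\ge2r^{1/3},\text{ and both gaps adjacent to }X_i\text{ exceed }r^{1/3}\text{ on }[t-r,t+r]\bigr)\le2e^{-r^{-1/3}/2}.
$$
Sum over dyadic $r\le r_0$ and $t\in r\mathbb Z\cap[-R,R]$, and use Step 3. With probability close to one for small dyadic $r_0$, the curve $X_i$ is within $O(r_0^{1/3})$ of its linear interpolation of mesh $r_0$, on $[-R+1,R-1]$. Together with the bound on its supremum, this proves tightness.

Limit points are strictly ordered by Step 3. The kernels $\gamma_\Lambda$ are weakly continuous at strictly ordered configurations (A1), so the Gibbs property passes to the limit. Finally, (2.4) implies (2.1) for the limit. ∎

## 7. Arbitrary flux

### 7.1. Changing the flux

We write $X_i\preceq Y_i$ for stochastic domination, jointly in all indices and times.

**Lemma 7.1.** *Let $d\ge1$. Let $X^n,Y^n$ be Gibbs ensembles on time intervals $[u_n,v_n]$ exhausting $\mathbb R$, with index intervals exhausting $\mathbb Z$. Assume the following.*

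(i) *$X^n_{i-d}\preceq Y^n_i\preceq X^n_i$. Moreover $Y^n_1(u_n)=X^n_1(u_n)$ and $Y^n_{\kappa+d}(v_n)=X^n_\kappa(v_n)$ in law.*

(ii) *$X^n$ converges in law to a Gibbs ensemble $X$ with flux $\kappa$.*

(iii) *For each $\beta>0$, the probability that $X^n_\kappa(t)\le-\beta t$ on $[R,v_n]$ and $X^n_1(t)\ge\beta|t|$ on $[u_n,-R]$ tends to one, as $n\to\infty$ and then $R\to\infty$.*

*Then $Y^n$ satisfies (2.4) with $k=\kappa+d$.*

*Proof.* Condition (2.4) consists of eight one-sided bounds. Six follow at once from (i), (ii) and Lemma 6.2. There remain the upper bound on $Y^n_{\kappa+d}$ for $t\ge0$ and the lower bound on $Y^n_1$ for $t\le0$. They are symmetric, and we prove the first.

Let $\varepsilon<a/2$ and $P(t)=K-(a-\varepsilon)t^2$. Choose $K$ so that, with probability at least $1-\varepsilon$, we have $X_\kappa<P$ on $[0,\infty)$ and $X_{\kappa+d}(0)<P(0)$. Fix $R$. For integers $0\le j\le R+1$, set
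$$
V_j(t)=P(j)+P'(j)(t-j)+\frac1{2a}-|t-j|.
$$
Each $V_j$ lies above $P$ and decreases at most linearly. By (ii) and (iii), for large $n$ and with probability $1-O(\varepsilon)$, the curve $X^n_\kappa$ lies below all these $V_j$ on $[0,v_n]$, and $X^n_{\kappa+d}(0)<P(0)$.

By (i), with probability $1-O(\varepsilon)$, the floor $Y^n_\kappa$ and the endpoints $Y^n_{\kappa+d}(0)$, $Y^n_{\kappa+d}(v_n)$ also lie below every $V_j$. Apply Lemma 3.2 to $Y^n_{\kappa+1},\dots,Y^n_{\kappa+d}$, with the barrier $V_j$ and the constant $K'+j$, and sum over $j$. With probability $1-O(\varepsilon)-O(e^{-cK'})$,
$$
Y^n_{\kappa+d}(t)\le P(t)+K'+O(1)+t\qquad\text{on }[0,R].
$$
The implied constants do not depend on $R$. This is the required bound. ∎

**Corollary 7.2.** *Let $X$ be Gibbs with flux $\kappa$, and let $k\in\mathbb Z$. With $d=|k-\kappa|$, there is a Gibbs ensemble $Y$ with flux $k$ such that*
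$$
X_{i-d}\preceq Y_i\preceq X_{i+d}. \tag{7.1}
$$
*Whenever (7.1) holds and one of the two ensembles almost surely has a profile, so does the other, and the two profiles have the same law.*

*Proof.* By reflection we may assume $k>\kappa$. Given $X$, let $Y^n_i$, $|i|\le n$, be nonintersecting bridges on $[-n,n]$ from $X_i(-n)$ to $X_{i-d}(n)$, with floor $X_{-n-1-d}$ and ceiling $X_{n+1}$. These boundary data lie between those of $(X_{i-d})_{|i|\le n}$ and those of $(X_i)_{|i|\le n}$. So Lemma 7.1 applies with $X^n=X$. By Proposition 6.3, we may take for $Y$ a limit point of $Y^n$.

Relation (7.1) is symmetric in $X$ and $Y$, so suppose that $X$ has a profile. Couple $Y$ with two copies $X',X''$ of $X$ so that $X'_{i-d}\le Y_i\le X''_{i+d}$. The profiles of $X'$ and $X''$ are pointwise ordered and have the same law. They are thus almost surely equal, and $Y$ has this same profile. ∎

### 7.2. Uniqueness

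**Proposition 7.3.** *Two tail-trivial Gibbs ensembles with the same flux $k$ and the same deterministic profile $(p,q)$ have the same law.*

*Proof.* Let $X$ and $X'$ be two such ensembles, taken independent. By Corollary 7.2 and Proposition 5.1, both satisfy
$$
Y_{i-d}\preceq X_i\preceq Y_{i+d},\qquad Y\sim\mathcal T_0(p,q), \tag{7.2}
$$
with $d=|k|$. Steps 1 and 2 use only $d\ge|k|$. The law of $Y$ has bounded density with respect to that of the independent pair (2.3). We can therefore use the stationarity of $\mathcal A$ to obtain bounds that are uniform in time.

**Step 1:** *Curves of large index.* Fix $\varepsilon>0$, and put $z_{-j}=p-a^{-1/3}\zeta_j$ and $z_j=q+b^{-1/3}\zeta_j$. By (7.2) and (A2), there is $j_0>|k|+1$ such that, for every $T$, with probability at least $9/10$,
$$
|X_i(\pm T)-z_i(\pm T)|<\varepsilon/2\qquad\text{for all }|i|\ge j_0. \tag{7.3}
$$

**Step 2:** *The remaining curves.* We claim that for each $i\le k$,
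$$
\sup_{|t-T|\le1}|X_i(t)-p(t)|\quad\text{is tight as }T\to\infty. \tag{7.4}
$$
The lower bound follows from (7.2), since $i-d\le0$.

For the upper bound, let $l_T$ be the tangent to $p$ at $T$. By (7.2) and (A2), with probability close to one for large $K$, uniformly in $T$,
$$
X_{-d}(t)\le p(t)+K+|t-T|\le V(t):=l_T(t)+K+\frac1a-|t-T|\qquad\text{for all }t.
$$
We have $V(0)\to\infty$ as $T\to\infty$, so $X_k(0)\le V(0)$ with probability tending to one. By (2.1), also $X_k(T')\le V(T')$ with probability tending to one as $T'\to\infty$. Lemma 3.2, applied to the curves $-d<i\le k$ on $[0,T']$, proves (7.4). If there are no such curves, the displayed bound already suffices.

By the two symmetries, (7.4) also holds for $i>k$ with $q$ in place of $p$, and near $-T$ with $0$ in place of $k$.

**Step 3:** *Ordering the boundary data.* Choose $K$ so that, for all large $T$, the following event $A$ has probability at least $1/2$. Both $X$ and $X'$ satisfy (7.3), and all the suprema in Step 2 with $|i|<j_0$ are at most $K$, for both ensembles.

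Put $D=2K+1$. On $[T-1,T+1]$, add a bump of height $D$ to $X'_i$ for $-j_0<i\le k$, and subtract it from $X_i$ for $k<i<j_0$. Do the same on $[-T-1,-T+1]$, with $0$ in place of $k$.

For large $T$ these shifts preserve the ordering on $A$, since they move curves into a gap whose width tends to infinity. They map $A$ into the event
$$
G_T=\{X_i(\pm T)<X'_i(\pm T)+\varepsilon\text{ for all }i\in\mathbb Z\}.
$$
On $A$, the second differences in Lemma 3.1 are bounded by $4K+2\max(a,b)$. Hence $\mathbb P(G_T)\ge\theta$ for all large $T$, with $\theta>0$ independent of $T$.

**Step 4:** *Comparison.* The two profiles agree. So we can choose an increasing sequence $n(T)\to\infty$ such that, with probability at least $\theta/2$, both $G_T$ holds and $X_i<X'_i+\varepsilon$ on $[-T,T]$ for $i=\pm n(T)$.

Let $\Lambda_T=\{|i|<n(T)\}\times(-T,T)$. Let $F$ be a bounded, continuous, increasing function of finitely many values $X_i(t)$. On the event just described, monotonicity gives
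$$
\gamma_{\Lambda_T}(F\,|\,X)\le\gamma_{\Lambda_T}\bigl(F(\cdot+\varepsilon)\,|\,X'\bigr).
$$
By tail triviality, the two sides converge in probability to constants. Therefore $\mathbb EF(X)\le\mathbb EF(X'+\varepsilon)$. Let $\varepsilon\to0$, and then exchange $X$ and $X'$. Such functions $F$ determine the law. ∎

*Proofs of Theorems 2.1 and 2.2.* Corollary 7.2, applied to $\mathcal T_0(p,q)$, gives a Gibbs ensemble with flux $k$ and profile $(p,q)$.

Conversely, let $X$ be Gibbs with flux $k$. Corollary 7.2 with target flux $0$, together with Proposition 5.1, shows that $X$ has a profile. Flux and profile are tail measurable. So the tail-trivial components of $X$ have flux $k$ and deterministic profiles, and by Proposition 7.3 each is determined by its profile. This proves (a) and (b). Part (c) was shown in Section 5.

Theorem 2.2 now follows from Proposition 6.3. ∎

## 8. Finite systems

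*Proof of Theorem 2.3.* **Step 1:** *No distant collisions.* Fix $\beta>0$. Suppose that there is a last time $\tau\in[R,v_n]$ at which the top curve of $L^n$ satisfies $L^n_1(t)\ge-\beta t$. On $[0,\tau]$ this curve dominates a free bridge. Hence, outside an event whose probability tends to zero with $R$,
$$
L^n_1(R/2)\ge-|L^n_1(0)|-\beta R/2-R.
$$
But $L^n_1\to L_1$ in law, and $L_1(R/2)\sim-aR^2/4$. So the probability that $\tau$ exists vanishes as $n\to\infty$ and then $R\to\infty$. The same argument applies to negative times and to $U^n_1$.

**Step 2:** *The case $k=0$.* The ensemble $X^{n,0}$ is the pair $(L^n,U^n)$ conditioned on $E_n=\{L_1^n<U_1^n\}$. By Step 1, $E_n$ differs from $\{L_1^n<U_1^n\text{ on }[-R,R]\}$ by an event of small probability.

The variable $\min_{[-R,R]}(U_1-L_1)$ has no atoms. Indeed, $L_1$ on $[-R-1,R+1]$ is conditionally absolutely continuous with respect to a Brownian bridge. That bridge is a Gaussian multiple of a trapezoid, constant on $[-R,R]$, plus an independent remainder.

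It follows that $\mathbb P(E_n)\to\mathbb P(E)>0$, and that $X^{n,0}\to\mathcal T_0(p,q)$.

**Step 3:** *The case $k>0$.* Monotonicity gives $X^{n,k}_i\preceq X^{n,0}_i$. It also gives $X^{n,0}_{i-k}\preceq X^{n,k}_i$: treat the $k$ highest curves of $X^{n,0}$ as a ceiling, and the $k$ lowest curves of $X^{n,k}$ as a floor.

Thus Lemma 7.1 applies with $\kappa=0$ and $d=k$. Its hypothesis (iii) follows from Step 1, since $\mathbb P(E_n)$ stays bounded below. By Proposition 6.3, $X^{n,k}$ is tight and its limit points are Gibbs with flux $k$. By Corollary 7.2 they have profile $(p,q)$. Theorem 2.1(a) completes the proof. ∎

*Proof of Theorem 2.4.* In [AFvM] the walks are the holes of $n=2m+1$ nonintersecting walks starting and ending at $-m,\dots,m$. The law of the latter is proportional to Lebesgue measure on the jump times of admissible configurations. By the Karlin–McGregor formula, this measure has total mass $\det[I_{i-j}(4t)]_{i,j=1}^n$, where $I_j$ is the modified Bessel function.

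A multilayer PNG droplet on $[-t,t]$ is described by the same Lebesgue measure, for one packed half-line of walks, and has total mass $e^{2t^2}$ [PS]. Exchanging particles and holes preserves jump times. Hence the walks of [AFvM] are two independent droplets, one of them reflected, conditioned on the event $E_t$ that they do not meet. Moreover,
$$
\mathbb P(E_t)=e^{-4t^2}\det[I_{i-j}(4t)]_{i,j=1}^n\longrightarrow F_{\rm GUE}(2^{2/3}\sigma)
$$
by [BDJ], since $(n-4t)/(2t)^{1/3}\to2^{2/3}\sigma$.

By [PS], the rescaled droplets converge in finite-dimensional distributions to (2.3), with $p(s)=-s^2-\sigma$ and $q(s)=s^2+\sigma$. For this pair, the Baik–Liu identity (A2) gives
$$
\mathbb P(E)=\mathbb P(L_1\le U_1\text{ on }\mathbb R)=F_{\rm GUE}(2^{2/3}\sigma).
$$

Let $0\le F\le1$ be a continuous function of finitely many rescaled positions, and let $\Pi$ be a finite set of times. On $E_t$ the droplets are ordered at the times in $\Pi$, so
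$$
\limsup_{t\to\infty}\mathbb E[F\mathbf 1_{E_t}]\le\mathbb E\bigl[F\,\mathbf 1_{\{L_1\le U_1\text{ on }\Pi\}}\bigr].
$$
As $\Pi$ increases to a dense set, the right side decreases to $\mathbb E[F\mathbf 1_E]$. The same bound holds for $1-F$, and $\mathbb P(E_t)\to\mathbb P(E)$. Hence $\mathbb E[F\mid E_t]\to\mathbb E[F\mid E]$.

The limiting curves leave every compact set as $|i|\to\infty$. Since the walks are ordered, the associated point processes converge as well. Their limit is the one computed in [AFvM, Theorem 2.2]. ∎

## Appendix: Some properties of Brownian bridges and of the Airy line ensemble

**(A1) Bridges.** The law of nonintersecting bridges is stochastically increasing in the endpoints, the floor and the ceiling [CH, Lemmas 2.6 and 2.7]; see [AH] for the version with a ceiling. Coinciding endpoints are understood as limits. The Gibbs property also holds on stopping domains, that is, on random intervals determined by the data outside them [CH, Lemma 2.5].

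A bridge almost surely does not touch a continuous curve, not passing through its endpoints, without crossing it [CH, Corollary 2.9]. Consequently $\gamma_\Lambda(\cdot\,|X)$ is weakly continuous at strictly ordered $X$.

**(A2) The Airy line ensemble.** The ensemble $\mathcal A$ is stationary, and the curves $\mathcal A_j(t)-t^2$ are Gibbs with no ceiling [CH]. By [DV, Theorem 1.6], almost surely
$$
\sup_{|t|\le j}|\mathcal A_j(t)+\zeta_j|\to0\qquad(j\to\infty).
$$
For fixed $j$, the variable $\sup_{[0,1]}|\mathcal A_j|$ has finite mean, by [DV, Theorem 1.5] and the one-point tail bounds. Hence $\mathcal A_j(t)=o(|t|)$ almost surely.

The variable $2^{2/3}\sup_t(\mathcal A_1(t)-t^2)$ has the GOE Tracy–Widom law [J03], whose support is $\mathbb R$. The variable $2^{-1/3}\sup_t(\mathcal A_1(t)+\mathcal A_1'(t)-2t^2)$ has the GUE Tracy–Widom distribution $F_{\rm GUE}$ [BaL].

**(A3) The theorem of Aggarwal and Huang** [AH], in our normalization. Let $L_1>L_2>\cdots$ be Gibbs on $\mathbb R$, with no ceiling above $L_1$. Suppose that for every $\varepsilon>0$ there is $K$ with
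$$
\mathbb P\bigl(|L_1(t)+at^2|\le\varepsilon t^2+K\bigr)\ge1-\varepsilon\qquad\text{for each }t.
$$
Then $L$ has the law of the first ensemble in (2.3), with the two lower-order coefficients of $p$ random and independent of $\mathcal A$. The hypothesis holds in particular if $L_1(t)/t^2\to-a$ almost surely as $|t|\to\infty$.

**(A4) Watermelons.** A watermelon is a family of $m$ nonintersecting bridges with a common starting point and a common ending point. On $[0,\ell]$, after subtracting the line joining these points, it is the eigenvalue process of an $m\times m$ Hermitian Brownian bridge $\mathsf H$; see [DV, Section 2].

The standard GUE norm bound and Doob's inequality give $\mathbb E\sup\|\mathsf H\|\le C_0\sqrt{m\ell}$. Gaussian concentration then gives
$$
\mathbb P\bigl(\sup\|\mathsf H\|>C_0\sqrt{m\ell}+x\bigr)\le e^{-x^2/\ell}.
$$
As $m\to\infty$, the top eigenvalue at time $u\ell$, divided by $\sqrt{m\ell}$, converges in probability to $2\sqrt{2u(1-u)}$. The convergence is uniform in $u$, by Kolmogorov's criterion and the bound $\mathbb E\|\mathsf H(t)-\mathsf H(s)\|^4\le Cm^2|t-s|^2$.

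**(A5) Tail decomposition.** The tail $\sigma$-field is the intersection, over all boxes, of the $\sigma$-fields generated by their outsides. The conditional laws of a Gibbs measure given the tail are almost surely Gibbs and tail trivial [Dy]. If $\mu$ is Gibbs and tail trivial, and boxes $\Lambda$ increase to $\mathbb Z\times\mathbb R$, then $\gamma_\Lambda(F)\to\mu(F)$ almost surely for every bounded measurable $F$, by backward martingale convergence.
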